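# Singularities of the components of a branch divisor

Claude

*Autonomous unpublished manuscript*

## Abstract

We ask which singular hypersurfaces can be a component of the branch divisor of a finite map between complex manifolds, when nothing is assumed on the other components. We prove a purity theorem: each component of the singular locus of such a hypersurface has codimension at most 2 in it. Moreover, its singularities are canonical wherever it is normal. This settles the question for hypersurfaces of $\mathbb P^n$ with isolated singularities: all of them occur for $n=2$, exactly the Du Val ones for $n=3$, and only the smooth ones for $n\ge4$. It also settles it for surfaces in $\mathbb P^3$ without cuspidal curves. Finally, we show that a normal component of the branch divisor of an endomorphism of $\mathbb P^n$ has degree at most $n$, which is sharp, and that a smooth one is a hyperplane or a plane conic.

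## Introduction

Many constructions in algebraic geometry start from a finite covering that ramifies over a given divisor, and they usually need the covering to be smooth. Here we study what this requirement imposes on the divisor.

**Definition.** A *covering* is a finite surjective holomorphic map $g:Z\to P$ between connected complex manifolds. A prime divisor $D\subset P$ is a *branch component* of $g$ if $g^*D$ is not reduced.

So we only ask that some sheet of $g$ ramifies over $D$. The remaining sheets and the rest of the branch divisor are arbitrary.

**Question.** Which singular divisors are branch components of some covering?

### Origins

By Zariski's purity theorem [Zar58], the branch locus of a covering is a divisor. Kawamata's lemma [Kaw81, Thm. 17] shows that every smooth divisor in a projective manifold is a branch component.

For singular $D$ there are two classical restrictions, each with an extra hypothesis.

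- Suppose that $D$ is normal and is the *whole* branch divisor. The local fundamental groups of its complement are cyclic [LS84], so the covering is locally cyclic and $D$ must be smooth.
- Suppose that *every* component of $g^*D$ has multiplicity at least $r$. Then $(P,(1-\frac1r)D)$ is klt [KM98, Prop. 5.20].

The results of [CL00], [Bea01] and [Hör17] on totally invariant hypersurfaces of endomorphisms of $\mathbb P^n$ also assume that every sheet ramifies.

None of this applies to a single component with a single ramified sheet. We do not know a printed formulation of the Question in this generality. To our knowledge it was undecided even for a threefold in $\mathbb P^4$ with one node.

### Our work

Our main result is the following.

**Theorem A** (Theorem 2.2, Corollary 3.3). *Let $D$ be a branch component of a covering.*

1. *Every irreducible component of $\operatorname{Sing}D$ has codimension at most $2$ in $D$.*
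2. *On its normal locus, $D$ has canonical singularities, all its sheaves of reflexive differentials are maximal Cohen–Macaulay, and its singular scheme is Cohen–Macaulay.*

The idea is as follows. If $Y\subset Z$ is a ramified sheet over $D$, then $g$ maps the double hypersurface $2Y$ to $D$. Hence forms on $D$ pull back to sections of the vector bundle $\Omega^p_Z|_Y$, however singular $Y$ is. The pushforward of this bundle gives a matrix factorisation of the equation of $D$, and the trace splits the forms on $D$ off it.

The same observation controls the normalisation of $D$ away from its cuspidal divisor. It also applies to discriminants of maps whose fibres have isolated singularities (Theorem 3.2). In projective space we obtain complete answers.

**Theorem B** (Theorem 4.2). *Let $D\subset\mathbb P^n$, $n\ge2$, be an irreducible hypersurface.*

1. *Suppose that $D$ has isolated singularities. Then $D$ is a branch component of some covering if and only if $n=2$, or $n=3$ and its singularities are Du Val, or $D$ is smooth.*
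2. *Suppose that $n=3$ and the normalisation map of $D$ is unramified in codimension one. Then $D$ is a branch component of some covering if and only if its normalisation has only quotient singularities.*

**Theorem C** (Theorems 4.3 and 4.5). *Let $V\subset \mathbb P^n$, $n\ge2$, be a branch component of an endomorphism of $\mathbb P^n$.*

1. *If $V$ is normal, then $\deg V\le n$. This is sharp for every $n$.*
2. *If $V$ is smooth, then it is a hyperplane or a plane conic.*
3. *If $V$ is a general projection of a smooth variety $X$, then $X\cong\mathbb P^{n-1}$.*

For example, $g_0g_1+g_2g_3$ is squarefree for any four quaternary forms of the same degree without common zeros in $\mathbb P^3$.

We do not classify the normal branch components of dimension at least 3 with non-isolated singularities; see Question 4.6.

### Relations to other work

Splitting differentials by a trace, and bounding the depth of $T^1$ through the depth of the tangent sheaf, are the steps of Schlessinger's proof of the rigidity of quotient singularities [Sch71]. There the singularity is dominated by a manifold. Our point is that an arbitrarily singular double hypersurface serves equally well. First infinitesimal neighbourhoods are a classical source of obstructions, as in [EGPS85]. The last part of Theorem C adapts Lazarsfeld's argument on smooth images of projective space [Laz84].

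### Content

Chapter 1 collects standard facts. Chapter 2 proves the purity theorem. Chapter 3 deals with pluricanonical forms. Chapter 4 treats coverings of projective space.

## Notation

| Symbol | Meaning |
|---|---|
| $P$, $n$ | a connected complex manifold and its dimension, $n\ge 2$ |
| $D$, $m$ | a prime divisor in $P$ and its dimension, $m=n-1$ |
| $\Omega_X^{[p]}$ | the double dual of $\Omega_X^p$, for $X$ normal |
| $T_X$ | the dual of $\Omega^1_X$ |
| $2Y$ | the subspace defined by $\mathcal I_Y^2$, for a hypersurface $Y$ in a manifold |

## 1. Conventions and preliminaries

We work with complex spaces. A variety is a reduced and irreducible complex space, and finite maps are proper. Everything in this chapter is well known.

### 1.1 Depth

A coherent sheaf on an $m$-dimensional variety is *maximal Cohen–Macaulay* (MCM) if all its stalks have depth $m$. On a normal variety, MCM sheaves are reflexive [BH93, Prop. 1.4.1].

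**Lemma 1.1.** *Let $\varphi:Y\to X$ be a finite surjective map of $m$-dimensional varieties, with $Y$ Cohen–Macaulay. If $\mathcal E\neq0$ is locally free on $Y$, then $\varphi_*\mathcal E$ is MCM.*

*Proof.* A system of parameters of $\mathcal O_{X,x}$ is also one of $\mathcal O_{Y,y}$, for each $y$ over $x$. Hence it is a regular sequence on $(\varphi_*\mathcal E)_x=\bigoplus_y\mathcal E_y$. ∎

### 1.2 Forms and finite maps

**Lemma 1.2.** *Let $\psi:W\to X$ be a finite surjective map of degree $e$ between normal varieties. There is an $\mathcal O_X$-linear map $\operatorname{Tr}:\psi_*\Omega_W^{[p]}\to\Omega_X^{[p]}$ with $\operatorname{Tr}\circ\,\psi^*=e\cdot\mathrm{id}$.*

*Proof.* By reflexivity we may remove a subset of codimension 2 from $X$. We may then assume that both spaces are smooth and that $\psi$ has the form $(t,w)\mapsto(t^r,w)$ near each point of $W$.

Define $\operatorname{Tr}$ by summing over the sheets. The result is holomorphic, because a holomorphic form invariant under $t\mapsto\zeta t$, for all $r$-th roots of unity $\zeta$, is the pullback of a holomorphic form in $(t^r,w)$. ∎

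Let $X$ be normal and let $\pi:X'\to X$ be a resolution. A local section $\sigma$ of $\mathcal O_X(kK_X)$ is a meromorphic $k$-canonical form on $X'$, so it has an order $\operatorname{ord}_E\sigma$ along each prime divisor $E$.

Suppose that $kK_X$ is Cartier with local generator $\sigma$. Then $X$ is *canonical* if $\operatorname{ord}_E\sigma\ge0$ for all $\pi$ and $E$, and *log terminal* if $\operatorname{ord}_E\sigma>-k$ for all $\pi$ and $E$.

**Lemma 1.3.** *Let $\psi:W\to X$ be as in Lemma 1.2. Let $W'$ be a resolution of the component of $W\times_XX'$ that dominates $X'$. If the pullback of $\sigma$ to $W'$ is holomorphic, then $\operatorname{ord}_E\sigma>-k$ for every $E$.*

*Proof.* The map $W'\to X'$ is proper, surjective and generically finite. Over a general point of $E$ it is finite, and locally of the form $(t,w)\mapsto(t^r,w)$. The pullback of $\sigma$ has order $r(\operatorname{ord}_E\sigma+k)-k$ along $t=0$. This is non-negative, so $\operatorname{ord}_E\sigma+k>0$. ∎

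### 1.3 The cuspidal divisor

Let $\nu:X\to D\subset P$ be the normalisation. On the smooth locus of $X$, let $\mathcal T$ be the saturation of $T_X$ in $\nu^*T_P$. There is an open set $U$ in the smooth locus, whose complement in $X$ has codimension at least 2, on which $\mathcal T$ is a subbundle of rank $m$.

**Definition 1.4.** The *cuspidal divisor* $R$ is the closure in $X$ of the zero divisor of $\det T_U\to\det\mathcal T$.

Dually,
$$\det\mathcal T^\vee=\mathcal O_U(K_X-R)\subset\mathcal O_U(K_X).\tag{1}$$

We have $R=0$ exactly when $\nu$ is unramified in codimension one. This holds if $D$ is normal, if $D$ has normal crossings in codimension one, or if $D$ is a general projection of a smooth projective variety.

## 2. Purity

In this chapter we show that a ramified sheet makes the reflexive differentials of $D$ Cohen–Macaulay. We then read off the codimension of the singular locus.

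### 2.1 Images of double hypersurfaces

**Proposition 2.1.** *Let $Y$ be a prime divisor in a manifold $Z$, and let $X$ be a normal variety of dimension $m$. Suppose that $\varphi:2Y\to X$ is finite and surjective. Then, for $0\le p\le m$, the sheaf $\Omega_X^{[p]}$ is a direct summand of*
$$\mathcal M^p:=\varphi_*\big(\Omega_Z^p|_Y\big).$$
*In particular, it is MCM.*

*Proof.* The hypersurface $Y$ is Cohen–Macaulay. By Lemma 1.1, $\mathcal M^p$ is MCM, hence reflexive.

**Step 1: a map to $\mathcal M^p$.** Let $y$ be a local equation of $Y$. The sheaf $\Omega^1_{2Y}$ is the quotient of $\Omega^1_Z|_{2Y}$ by $d(y^2)=2y\,dy$, and this form vanishes modulo $y$. Therefore
$$\Omega^1_{2Y}|_Y=\Omega^1_Z|_Y .$$
So the differential of $\varphi$ gives a map $(\varphi|_Y)^*\Omega^1_X\to\Omega^1_Z|_Y$. Its composition with $\Omega^1_Z|_Y\to\Omega^1_Y$ is the usual pullback of forms.

Exterior powers and adjunction give a map $\Omega_X^p\to\mathcal M^p$. Since the target is reflexive, this extends to
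$$\alpha:\Omega_X^{[p]}\to\mathcal M^p .$$

**Step 2: a map back.** Let $W$ be the normalisation of $Y$, and let $\psi:W\to X$ be the induced map, of degree $e$. Restricting ambient forms to $W$ and taking the trace gives
$$\beta:\mathcal M^p\to\psi_*\Omega_W^{[p]}\xrightarrow{\ \operatorname{Tr}\ }\Omega_X^{[p]} .$$
By Step 1 and Lemma 1.2, $\beta\alpha=e\cdot\mathrm{id}$ on a dense open set. As $\Omega_X^{[p]}$ is torsion-free, this holds everywhere. ∎

### 2.2 The singular scheme

The *singular scheme* $\Sigma\subset D$ is defined locally by an equation $h$ of $D$ and its partial derivatives.

**Theorem 2.2.** *Let $D$ be a branch component of a covering $g:Z\to P$.*

1. *On the normal locus of $D$, the sheaves $\Omega_D^{[p]}$ are MCM, and $\Sigma$ is empty or Cohen–Macaulay of pure codimension $2$ in $D$.*
2. *Every irreducible component of $\operatorname{Sing}D$ has codimension at most $2$ in $D$.*

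*Proof.* **1)** Remove the non-normal locus of $D$ from $P$, and its preimage from $Z$. We may thus assume that $D$ is normal.

Choose a prime divisor $Y$ with $g^*D\ge 2Y$. Then $h\circ g\in\mathcal I_Y^2$, so $g$ restricts to a finite map $2Y\to D$. It is surjective because $D$ is irreducible of the same dimension. Proposition 2.1 gives the first claim.

The sheaf $\omega_D=\Omega_D^{[m]}$ is invertible by adjunction. The reflexive sheaves $T_D$ and $\Omega_D^{[m-1]}\otimes\omega_D^{-1}$ agree on the smooth locus, so they are isomorphic. Hence $T_D$ is MCM.

Now consider the exact sequence
$$0\to T_D\to T_P|_D\xrightarrow{\ dh\ }\mathcal O_D(D)\to\mathcal O_\Sigma(D)\to0 .$$
Its first three terms have depth $m$. By the depth lemma [BH93, Prop. 1.2.9], the image of $dh$ has depth at least $m-1$. By the same lemma, $\mathcal O_\Sigma$ has depth at least $m-2$ at each point of $\Sigma$. Normality gives $\dim\Sigma\le m-2$. So depth and dimension both equal $m-2$ at each point of $\Sigma$.

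**2)** Let $S$ be a component of $\operatorname{Sing}D$ of codimension at least 2. Near a general point of $S$, the hypersurface $D$ is regular in codimension one, hence normal by Serre's criterion. By 1), the codimension of $S$ is exactly 2. ∎

**Remark 2.3.** By [Eis80], an MCM sheaf on $D$ is locally the cokernel of a square matrix $A$ belonging to a factorisation $AB=BA=h\cdot\mathbf I$. In these terms, a ramified sheet forces the vector fields of $D$ to come from a matrix factorisation of $h$. The proof shows that this is impossible for an isolated singularity of dimension at least 3.

## 3. Pluricanonical forms

We now bound the poles of pluricanonical forms on a resolution of $D$. Neither the normality of $D$ nor the finiteness of the ambient map is needed, so we work in a more general setting.

**Setting $(*)$.** Let $f:Z\to P$ be a holomorphic map of manifolds and let $Y\subset Z$ be a subvariety. Assume that $f$ maps $Y$ finitely onto the prime divisor $D$, and that $df$ is not surjective at any point of $Y$.

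A ramified sheet of a covering satisfies $(*)$, because $d(h\circ g)$ vanishes along it while $dh\ne0$ at a general point of $D$.

Let $W$ be the normalisation of $Y$, with its map $j:W\to Z$. Let $\nu:X\to D$ be the normalisation of $D$. There is a finite surjective map $\psi:W\to X$ with $\nu\psi=fj$. We keep $U$, $\mathcal T$ and $R$ from §1.3.

### 3.1 Extension of forms

**Lemma 3.1.** *On $\psi^{-1}(U)$, the differential $df:j^*T_Z\to\psi^*\nu^*T_P$ takes values in $\psi^*\mathcal T$. It is onto $\psi^*\mathcal T$ at a general point.*

*Proof.* At a general point $\psi$ is étale and $\nu$ is an immersion. There the image of $df$ contains the image of $T_W$, which is the $m$-dimensional fibre of $\psi^*\mathcal T$. The rank of $df$ is at most $m$, so the two spaces coincide.

Hence the induced map from $j^*T_Z$ to the line bundle $\psi^*(\nu^*T_P/\mathcal T)$ vanishes on a dense open set. It therefore vanishes on all of $\psi^{-1}(U)$. ∎

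**Theorem 3.2.** *In the setting $(*)$, let $k\geq1$ and let $\sigma$ be a local section of $\mathcal O_X(k(K_X-R))$. Then, as a $k$-canonical form, $\sigma$ satisfies*
$$\operatorname{ord}_E\sigma>-k$$
*for every prime divisor $E$ on every resolution of $X$.*

*Proof.* Dualise the map of Lemma 3.1, take its $m$-th exterior power and then the $k$-th tensor power. By (1), we get on $\psi^{-1}(U)$ a map
$$\psi^*\mathcal O_U(k(K_X-R))\to (j^*\Omega_Z^m)^{\otimes k}.$$
Let $\tau$ be the image of $\sigma$. The target is locally free on all of the normal variety $W$. The complement of $\psi^{-1}(U)$ has codimension at least 2, because $\psi$ is finite. So $\tau$ extends holomorphically across this complement.

Let $W'$ be as in Lemma 1.3. The differential of $W'\to Z$ sends $\tau$ to a holomorphic $k$-canonical form on $W'$. Since $\nu\psi=fj$, this form agrees with the pullback of $\sigma$ on a dense open set. Lemma 1.3 concludes. ∎

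### 3.2 Consequences

**Corollary 3.3.** *In the setting $(*)$, the divisor $D$ has canonical singularities on its normal locus.*

*Proof.* On that locus $X=D$, $R=0$ and $K_D$ is Cartier. By Theorem 3.2 with $k=1$, the orders of a local generator of $\omega_D$ are integers greater than $-1$. ∎

This completes the proof of Theorem A. The corollary also applies to every divisorial component of the discriminant of a proper flat map of manifolds whose fibres have isolated singularities, since the critical locus is then finite over $P$.

**Corollary 3.4.** *In the setting $(*)$, suppose $n=3$. Then $X$ has only quotient singularities outside the support of $R$.*

*Proof.* We may assume $R=0$. By Theorem 3.2 with $k=1$, all local sections of $\omega_X$ are holomorphic on a resolution. For normal surfaces this characterises rational singularities [Lau72].

Rational surface singularities have finite local class groups [Lip69, §17], so locally some multiple $kK_X$ is Cartier. Theorem 3.2 for this $k$ shows that $X$ is log terminal. Log terminal surface singularities are quotient singularities [KM98, Prop. 4.18]. ∎

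**Example 3.5.** The divisor $R$ cannot be ignored. The covering
$$g:\mathbb C^3\to\mathbb C^3,\qquad (x,y,z)\mapsto\big(x,\ y,\ z^4+4(x^3+y^3)z\big)$$
ramifies along the elliptic cone $Y=\{x^3+y^3+z^3=0\}$. On $Y$ it equals $(x,y,-3z^4)$, which is birational onto its image. So $Y$ is the normalisation of a branch component, although its vertex is not a quotient singularity. Here $R$ is the divisor of $z^2$.

**Remark 3.6.** Both the smoothness of $Z$ and the finiteness assumption are needed. Locally, every normal hypersurface $h=0$ is the branch divisor of the normal double cover $t^2=h$. If one allows generically finite maps, then every prime divisor in a projective manifold occurs: take a log resolution and apply Kawamata's lemma.

## 4. Coverings of projective space

We first construct coverings with a prescribed branch component, which makes the previous restrictions sharp. Then we specialise to endomorphisms.

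### 4.1 Arbitrary coverings

**Proposition 4.1.** *Let $D\subset\mathbb P^n$ be an irreducible hypersurface whose normalisation $X$ has only quotient singularities. Then $D$ is a branch component of some covering of $\mathbb P^n$.*

*Proof.* **Step 1: a smooth variety finite over $D$.** The variety $X$ is the coarse space of a smooth separated Deligne–Mumford stack with trivial generic stabiliser [Vis89, Prop. 2.8]. Such a stack is a quotient stack [EHKV01, Thm. 2.18]. By [KV04, Thm. 1], a smooth separated Deligne–Mumford quotient stack with quasi-projective coarse space has a finite flat cover by a smooth quasi-projective scheme.

Taking a connected component, we obtain a smooth projective variety $Y$ with a finite surjection onto $D$.

**Step 2: the covering.** Let $L$ be the pullback of $\mathcal O(1)$ to $Y$, and let $x=(x_0,\dots,x_n)$ be the sections of $L$ given by the coordinates. Choose a matrix $A$ of order $n+1$ with distinct eigenvalues and with no eigenline on $D$. Define
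$$g:Y\times\mathbb P^1\to\mathbb P^n,\qquad (y,[u:v])\mapsto[\,u^2x(y)+v^2Ax(y)\,].$$
This is a morphism, because $x(y)$ is never an eigenvector of $A$. The line bundle $g^*\mathcal O(1)=L\boxtimes\mathcal O(2)$ is ample, so $g$ is finite, and it is surjective for dimension reasons.

Let $h$ be the equation of $D$. Since $h(x)=0$ on $Y$, the section $h(u^2x+v^2Ax)$ is divisible by $v^2$. So $g^*D$ is not reduced. ∎

**Theorem 4.2.** *Let $D\subset\mathbb P^n$ be an irreducible hypersurface.*

1. *If $D$ has isolated singularities, then it is a branch component of some covering if and only if $n=2$, or $n=3$ and $D$ has Du Val singularities, or $D$ is smooth.*
2. *If $n=3$ and $R=0$, then $D$ is a branch component of some covering if and only if its normalisation has only quotient singularities.*

*Proof.* In all the listed cases the normalisation is smooth or has quotient singularities, so Proposition 4.1 gives a covering.

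Conversely, let $D$ be a branch component. Part 2 is Corollary 3.4. For part 1, if $n\ge4$ then an isolated singular point has codimension at least 3 in $D$, which Theorem 2.2 excludes. If $n=3$ then $D$ is normal, hence canonical by Corollary 3.3. Canonical surface singularities are the Du Val ones [KM98, §4.2]. ∎

### 4.2 Endomorphisms

When the source is also $\mathbb P^n$, we can apply Theorem A at the vertex of the affine cone.

**Theorem 4.3.** *Let $V\subset\mathbb P^n$, $n\ge2$, be a branch component of degree $\delta$ of an endomorphism $g$ of $\mathbb P^n$.*

1. *If $V$ is normal, then $\delta\le n$. Equality occurs for every $n$.*
2. *If $V$ is smooth, then $\delta=1$ or $(n,\delta)=(2,2)$.*

*Proof.* The forms defining $g$ give a covering $G:\mathbb C^{n+1}\to\mathbb C^{n+1}$. If $h$ is the equation of $V$, then $h\circ G$ is not squarefree. So the cone $D=\{h=0\}$, which has dimension $n$, is a branch component of $G$.

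**1)** The hypersurface $D$ is regular in codimension one, hence normal. By Corollary 3.3 it is canonical. The residue of $dx_0\wedge\dots\wedge dx_n/h$ generates $\omega_D$, and it has order $n-\delta$ along the exceptional divisor of the blow-up of the vertex. Therefore $\delta\le n$.

For equality take $h=x_0^n-x_1\cdots x_n$. The singular points of this hypersurface lie where $x_0$ and two other coordinates vanish, so it is normal. The pullback of $h$ under
$$[s:t_1:\dots:t_n]\mapsto[\,t_1\cdots t_n+s^n:t_1^n:\dots:t_n^n\,]$$
is divisible by $s^n$.

**2)** If $\delta\ge2$, then the vertex is an isolated singular point of $D$, of codimension $n$. Theorem 2.2 gives $n=2$, and then 1) gives $\delta=2$. ∎

**Corollary 4.4.** *Let $h\in\mathbb C[x_0,\dots,x_n]$, $n\geq 2$, define a smooth hypersurface of degree at least $2$ other than a plane conic. Let $g_0,\dots,g_n$ be a regular sequence of forms of the same positive degree, in any number of variables. Then $h(g_0,\dots,g_n)$ is squarefree.*

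*Proof.* The restrictions of the $g_i$ to a general linear subspace of dimension $n+1$ define an endomorphism of $\mathbb P^n$. A repeated factor would survive this restriction, contradicting Theorem 4.3. ∎

Our last result treats non-normal hypersurfaces with smooth normalisation. We use three facts about a projective manifold $X$ of dimension $m$.

- If a general point of $X$ lies on a curve $C$ with $K_X\cdot C<0$, then $X$ is uniruled [MM86].
- A general deformation of a free rational curve avoids any given closed subset of codimension at least 2, and meets any given dense Zariski open set [Kol96, II.3].
- If $X$ is uniruled and $-K_X\cdot C\ge m+1$ for all free rational curves $C$, then $X\cong\mathbb P^m$. This is the main theorem of [CMS02], applied to a minimal covering family.

**Theorem 4.5.** *Let $V\subset\mathbb P^n$, $n\ge2$, be an irreducible hypersurface with smooth normalisation $X$ and with $R=0$. Then $V$ is a branch component of an endomorphism of $\mathbb P^n$ if and only if $X\cong\mathbb P^{n-1}$.*

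*Proof.* Suppose that $V$ is a branch component of an endomorphism. We use the notation of Chapter 3 with $Z=P=\mathbb P^n$. Since $R=0$, we have $\mathcal T=T_U$. Lemma 3.1 gives a map
$$j^*T_{\mathbb P^n}\to\psi^*T_X\quad\text{on }\psi^{-1}(U),$$
which is surjective over a dense Zariski open set $U_0\subset U$.

**Step 1: positivity on curves.** Let $\gamma:C\to U$ be a non-constant map from a smooth projective curve whose image meets $U_0$. We claim that $\gamma^*T_X$ is ample.

There is a finite cover $C'\to C$ on which $\gamma$ lifts to $W$. As $j$ is finite, the pullback of $T_{\mathbb P^n}$ to $C'$ is ample. It maps generically onto the pullback of $T_X$. On a curve, a bundle containing an ample subsheaf of full rank is ample, and ampleness descends along finite surjective maps. This proves the claim.

**Step 2: rational curves.** General complete intersection curves lie in $U$ and meet $U_0$; if $m=1$ we take $X$ itself. By Step 1 they have negative canonical degree, so $X$ is uniruled.

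Any free rational curve deforms to one satisfying the hypotheses of Step 1. On such a curve $T_X$ splits as $\bigoplus_{i=1}^m\mathcal O(a_i)$ with all $a_i\ge1$. Moreover some $a_i\ge2$, because $T_{\mathbb P^1}$ maps non-trivially to it. So the anticanonical degree is at least $m+1$, and $X\cong\mathbb P^{m}$.

**Step 3: the converse.** Suppose $X\cong\mathbb P^{n-1}$. Then $V$ is the image of a finite map given by a vector $p(t)$ of forms of some degree $q$ in $t_1,\dots,t_n$. Replacing each $t_i$ by $t_i^2$, we may assume $q\ge2$.

Let $h$ be the equation of $V$, and choose $a\in\mathbb C^{n+1}$ with $h(a)\ne0$. Since $h(p(t))=0$, the vector $p(t)+s^qa$ vanishes only for $s=0$ and $t=0$. It therefore defines an endomorphism of $\mathbb P^n$, and $h(p(t)+s^qa)$ is divisible by $s^q$. ∎

We end with the case left open. By Proposition 4.1, a positive answer would complete the classification of normal branch components in $\mathbb P^n$.

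**Question 4.6.** Does a normal branch component of dimension at least 3 have only quotient singularities?

## References

[Bea01] A. Beauville, *Endomorphisms of hypersurfaces and other manifolds*, Internat. Math. Res. Notices (2001).

[BH93] W. Bruns, J. Herzog, *Cohen–Macaulay rings*, Cambridge University Press, 1993.

[CL00] D. Cerveau, A. Lins Neto, *Hypersurfaces exceptionnelles des endomorphismes de $\mathbb{CP}(n)$*, Bol. Soc. Brasil. Mat. 31 (2000).

[CMS02] K. Cho, Y. Miyaoka, N. I. Shepherd-Barron, *Characterizations of projective space and applications to complex symplectic manifolds*, Adv. Stud. Pure Math. 35 (2002).

[EGPS85] G. Ellingsrud, L. Gruson, C. Peskine, S. A. Strømme, *On the normal bundle of curves on smooth projective surfaces*, Invent. Math. 80 (1985).

[EHKV01] D. Edidin, B. Hassett, A. Kresch, A. Vistoli, *Brauer groups and quotient stacks*, Amer. J. Math. 123 (2001).

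[Eis80] D. Eisenbud, *Homological algebra on a complete intersection, with an application to group representations*, Trans. Amer. Math. Soc. 260 (1980).

[Hör17] A. Höring, *Totally invariant divisors of endomorphisms of projective spaces*, Manuscripta Math. 153 (2017).

[Kaw81] Y. Kawamata, *Characterization of abelian varieties*, Compositio Math. 43 (1981).

[KM98] J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge University Press, 1998.

[Kol96] J. Kollár, *Rational curves on algebraic varieties*, Springer, 1996.

[KV04] A. Kresch, A. Vistoli, *On coverings of Deligne–Mumford stacks and surjectivity of the Brauer map*, Bull. London Math. Soc. 36 (2004).

[Lau72] H. Laufer, *On rational singularities*, Amer. J. Math. 94 (1972).

[Laz84] R. Lazarsfeld, *Some applications of the theory of positive vector bundles*, in Complete intersections, Lecture Notes in Math. 1092, Springer, 1984.

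[Lip69] J. Lipman, *Rational singularities, with applications to algebraic surfaces and unique factorization*, Publ. Math. IHÉS 36 (1969).

[LS84] Lê D. T., K. Saito, *The local $\pi_1$ of the complement of a hypersurface with normal crossings in codimension 1 is abelian*, Ark. Mat. 22 (1984).

[MM86] Y. Miyaoka, S. Mori, *A numerical criterion for uniruledness*, Ann. of Math. 124 (1986).

[Sch71] M. Schlessinger, *Rigidity of quotient singularities*, Invent. Math. 14 (1971).

[Vis89] A. Vistoli, *Intersection theory on algebraic stacks and on their moduli spaces*, Invent. Math. 97 (1989).

[Zar58] O. Zariski, *On the purity of the branch locus of algebraic functions*, Proc. Nat. Acad. Sci. USA 44 (1958).
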